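\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bL}{\mathbf{L}}
\renewcommand{\phi}{\varphi}

\title{Signed coupled free energy and a probabilistic approach to constant scalar curvature K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the probabilistic construction of K\"ahler--Einstein metrics to constant scalar curvature K\"ahler (cscK) metrics in an arbitrary polarization. To a polarized manifold $(X,L)$ we attach canonical algebraic volume forms on products $X^N$, built from the Slater determinants of $\ell^2L$ and $\ell^2L+\ell K_X$. Their integrability exponents are log canonical thresholds of an explicit pair of ideals. We prove that these numbers converge, and that the limit exceeds $1$ if and only if $\Aut(X,L)$ is finite and $c_1(L)$ contains a cscK metric. A single level $\ell$ suffices to certify existence.

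In this case the associated random point processes satisfy a large deviation principle whose rate function is the Mabuchi K-energy, and the cscK metric is the limit in probability of the balanced Fubini--Study metrics of the sampled points. Continuous automorphism groups are treated by a moment map constraint. The starting point is the coupled free energy of Aoi--Nakamura, applied to a decomposition of $K_X$ with a negative term.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a projective manifold of dimension $n\geq1$ and $L$ an ample line bundle on $X$. By Chen--Cheng \cite{CC} and Berman--Darvas--Lu \cite{BDL}, the existence of a cscK metric in $c_1(L)$ is equivalent to the coercivity of the Mabuchi K-energy modulo automorphisms. Algebraic characterizations were developed by Chi Li \cite{Li}, Boucksom--Jonsson \cite{BJytd} and Darvas--Zhang \cite{DZ}, and Trusiani \cite{Tru} proved the uniform Yau--Tian--Donaldson conjecture. These criteria quantify over all degenerations of $(X,L)$, and they do not give a formula for the metric.

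For K\"ahler--Einstein metrics, Berman \cite{Ber17,Ber18} found an approach of a different kind. When $L=\pm K_X$, a power of the Slater determinant of $H^0(X,kL)$ is a canonical volume form on $X^N$. If $K_X$ is ample, the empirical measure of a random point of $X^N$ converges to the K\"ahler--Einstein volume form, and the fluctuations are governed by a large deviation principle whose rate function is the free energy of \cite{Ber13}. If $X$ is Fano, the integrability of this volume form is measured by one log canonical threshold at each level. This leads to uniform Gibbs stability, which implies the existence of a K\"ahler--Einstein metric by Fujita--Odaka \cite{FO} and Berman \cite{BerQP}. Andreasson--Berman--Svensson \cite{ABS} extended the framework to Fano manifolds with vector fields.

This leaves the question of whether cscK metrics in a general polarization admit such a construction and such a criterion. A closely related problem, that of producing random Bergman metrics whose large deviations are described by a geometric functional such as the K-energy, goes back to Ferrari--Klevtsov--Zelditch \cite{FKZ}. The first obstacle is that no power of the Slater determinant of $L$ is a volume form unless $K_X$ is proportional to $L$. To our knowledge no substitute has been proposed.

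We answer the question by using an idea of Aoi--Nakamura \cite{AN}. For a decomposition $\pm K_X=L_1+\cdots+L_m$ into ample classes, they regard the pluricomplex energies $E_{L_i}$ as functions of one and the same measure, and they quantize the sum of these energies by a product of Slater determinants on one and the same $X^N$. Once a negative term is allowed, every polarized manifold has such a decomposition:
$$
K_X=(\ell L+K_X)-\ell L,\qquad \ell\gg1 .
$$
The corresponding {\it signed coupled free energy} is
$$
F_\ell=\Ent+E_{\ell L+K_X}-E_{\ell L}.
$$
Boucksom--Jonsson \cite{BJdiv,BJsyn} observed that the K-energy is the sum of the entropy and the derivative of $E_L$ in the direction $K_X$, so $F_\ell$ is a finite difference approximation of the K-energy. Quantizing $F_\ell$ gives the following results.

\begin{itemize}
\item We define canonical volume forms on $X^N$ and microscopic stability thresholds for every polarized manifold.
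\item We prove that the thresholds converge and that their limit detects the existence of a cscK metric, in both directions.
\item We prove a large deviation principle with the K-energy as rate function, jointly for the empirical measure and for a random Bergman metric.
\end{itemize}

\subsection{The canonical volume forms}

For a large integer $\ell$ we set
$$
k=\ell^2,\qquad \bL=kL,\qquad \bL'=kL+\ell K_X,\qquad d=h^0(\bL),\qquad d'=h^0(\bL'),\qquad N=k^{2n+3}dd'.
$$
Let $\det S(y_1,\dots,y_d)=\det(s_i(y_j))$ be the Slater determinant of a basis of $H^0(X,\bL)$. We divide the $N$ points into $p=N/d$ blocks in all possible ways and put
\begin{equation}\label{defD}
D(x)=\frac1{N!}\sum_{\sigma\in \mathfrak S_N}\ \prod_{b=0}^{p-1}\frac1{d!}\left|\det S(x_{\sigma(bd+1)},\dots,x_{\sigma(bd+d)})\right|^2 .
\end{equation}
This is the density of the union of $p$ independent determinantal point processes. We define $D'$ in the same way from $\bL'$. Since $\bL'-\bL=\ell K_X$, the expression
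$$
\mathbf m_\ell=(D'/D)^{1/\ell}
$$
is a singular volume form on $X^N$. Up to a constant factor it depends only on $(X,L)$ and $\ell$.

We fix a K\"ahler form $\omega\in c_1(L)$ with normalized volume form $dV$, and write $\mathbf m_\ell=\rho_\ell\,dV^{\otimes N}$.

\begin{definition}
The microscopic stability threshold at level $\ell$ is
$$
\gamma_\ell(X,L)=\sup\left\{\gamma\geq0\ \middle|\ \int_{X^N}\rho_\ell^\gamma\,dV^{\otimes N}<\infty\right\}.
$$
We call $(X,L)$ uniformly Gibbs stable if $\liminf_\ell\gamma_\ell(X,L)>1$.
\end{definition}

This is an algebraic invariant. Let $\mathfrak a$ be the ideal on $X^N$ generated by the products of determinants in \eqref{defD}, and let $\mathfrak a'$ be the analogous ideal for $\bL'$. The change of variables formula on a log resolution of $\mathfrak a\cdot\mathfrak a'$ gives
\begin{equation}\label{lct}
\gamma_\ell(X,L)=\min_F\frac{\ell\,A_{X^N}(F)}{\ord_F\mathfrak a-\ord_F\mathfrak a'}\in\mathbb Q\cup\{+\infty\}.
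\end{equation}
Here $A_{X^N}$ is the log discrepancy, and $F$ runs over the prime divisors of the resolution for which the denominator is positive.

\subsection{Finite automorphism group}

Throughout the paper $a=2^{-n}$.

\begin{thm}[Theorem \ref{threshold}]\label{A}
The sequence $\gamma_\ell(X,L)$ converges in $(0,+\infty]$. There are constants $C_0,\ell_0$, depending only on $(X,L)$, such that the following are equivalent.

\medskip

{\rm (i)} $\Aut(X,L)$ is finite and $c_1(L)$ contains a cscK metric;

{\rm (ii)} $(X,L)$ is uniformly Gibbs stable;

{\rm (iii)} $\gamma_\ell(X,L)>1+C_0\ell^{-a}$ for one integer $\ell\geq\ell_0$.
\end{thm}

A general configuration $x\in X^N$ determines two objects. The first is its empirical measure $\delta_x=N^{-1}\sum_j\delta_{x_j}$. The second is a K\"ahler form $\omega_x\in c_1(L)$. It is $k^{-1}$ times the pullback of the Fubini--Study form under the embedding by $|\bL|$ for which the points $x_1,\dots,x_N$ are balanced (see \S\ref{quantized}).

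\begin{thm}[Theorem \ref{LDP}]\label{B}
Suppose that the conditions of Theorem \ref{A} hold. Then $\mathbf m_\ell$ has finite mass for large $\ell$. With respect to the normalized measure, the law of $\delta_x$ and the law of $\omega_x$ satisfy large deviation principles with speed $N$ and rate function $M-\inf M$, where $M$ is the K-energy. In particular, $\omega_x$ converges in probability, as a current, to the cscK metric, and $\delta_x$ converges in probability to its normalized volume form.
\end{thm}

\subsection{General automorphism group}

If $c_1(L)$ contains a cscK metric, then the identity component $G$ of $\Aut(X,L)$ is reductive and the Futaki invariant vanishes. Assuming these two conditions, we follow \cite{ABS} and break the symmetry by a moment map $m$. Restricting $F$ in \eqref{lct} to divisors whose center meets the locus of almost semistable configurations gives a reduced threshold $\gamma^{\rm red}_\ell(X,L)$ (Definition \ref{defred}).

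\begin{thm}[Theorems \ref{poly} and \ref{LDP}]\label{C}
Assume that $G$ is reductive and that the Futaki invariant of $(X,L)$ vanishes. Then $c_1(L)$ contains a cscK metric if and only if $\liminf_\ell\gamma_\ell^{\rm red}(X,L)>1$. In this case the conclusions of Theorem \ref{B} hold for the restriction of $\mathbf m_\ell$ to $\{|m(\delta_x)|\leq1/\ell\}$, with the rate function restricted to measures of zero moment. The limit is the unique cscK metric whose volume form has zero moment.
\end{thm}

\begin{rem}
The probabilistic results of \cite{AN} assume that the $L_i$ have equal volumes, and the large deviation principle there is at positive temperature and conditional on a conjecture of Hultgren. In our decomposition the volumes differ in general, and one term has a negative temperature that is unbounded in $\ell$. The sum over blocks in \eqref{defD} deals with both points. By an inequality of Gurvits \cite{Gur}, it is comparable to a Kempf--Ness norm, which can be estimated from both sides.

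For $L=\pm K_X$ our measures differ from those of Berman, who uses a single determinant. We make no claim about his conjectures for that ensemble (see \cite[Conjecture 15]{XZ}).
\end{rem}

The paper is organized as follows. Section 2 compares the signed coupled free energy with the K-energy. Section 3 expresses $\rho_\ell$ through quantized energies and proves an upper and a lower estimate for its integrals. Section 4 derives the stability criteria, and Section 5 the large deviation principle.

\section{CscK metrics and functionals}

We use $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and normalize curvature forms so that they represent Chern classes. We give $L$ a metric with curvature $\omega$, and $K_X$ the metric induced by $dV$, whose curvature is $\theta=-\mathrm{Ric}\,\omega$. Put
$$
\omega'=\omega+\theta/\ell .
$$
Then $\bL$ and $\bL'$ have curvature $k\omega$ and $k\omega'$. The letter $\alpha$ stands for either $\omega$ or $\omega'$, and $\ell$ is always assumed large. Constants denoted by $C$ do not depend on $\ell$ or on the measures and potentials under consideration.

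\subsection{Functionals on the space of probability measures}

Let $\cP(X)$ be the space of probability measures with the weak topology. By a volume form we mean a smooth positive element of $\cP(X)$. Let $\cH(\alpha)$ be the space of smooth K\"ahler potentials. We write $\alpha_\phi=\alpha+dd^c\phi$ and $\MA_\alpha(\phi)=\alpha_\phi^n/\int\alpha^n$, and we set
$$
\cE_\alpha(\phi)=\int_0^1\!\!\int_X\phi\,\MA_\alpha(t\phi)\,dt,\qquad
E_\alpha(\mu)=\sup_{\phi\in\cH(\alpha)}\left(\cE_\alpha(\phi)-\int_X\phi\,d\mu\right).
$$
The first formula makes sense for every smooth function $\phi$. The subscript is dropped when $\alpha=\omega$. The nonnegative quantity
$$
\Delta_\alpha(\mu,\phi)=E_\alpha(\mu)-\cE_\alpha(\phi)+\int_X\phi\,d\mu
$$
measures the distance of the pair $(\mu,\phi)$ from the diagonal $\mu=\MA_\alpha(\phi)$.

Let $\Ent$ be the entropy relative to $dV$, and put
$$
A_\mu=1+\Ent(\mu).
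$$
Recall that $\int u\,d\mu\leq\Ent(\mu)+\log\int e^udV$. Together with the positivity of Tian's alpha invariant, this gives
\begin{equation}\label{alpha}
\int_X(\sup\phi-\phi)\,d\mu\leq CA_\mu\quad(\phi\in\cH(\alpha)),\qquad 0\leq E_\alpha(\mu)\leq CA_\mu .
\end{equation}
Suppose that $\phi\in\cH(\alpha)$, $\sup\phi=0$ and $\mu=\MA_\alpha(\phi)$. Integration by parts shows that $\int(-\phi)\alpha_\phi^j\wedge\alpha^{n-j}$ increases with $j$. Since $-C\alpha\leq\theta\leq C\alpha$, we get
\begin{equation}\label{mixed}
\left|\int_X\phi\,\theta^i\wedge\alpha_\phi^j\wedge\alpha^{n-i-j}\right|\leq C\int_X(-\phi)\,d\mu\leq C(1+E_\alpha(\mu))\leq CA_\mu .
\end{equation}

We use the following facts from \cite{BBGZ,BBEGZ}. Here $I(\phi,\psi)=\int(\phi-\psi)(\MA(\psi)-\MA(\phi))$.

\begin{enumerate}
\item[(F1)] A measure $\mu$ of finite entropy equals $\MA(\phi_\mu)$ for a unique finite energy potential $\phi_\mu$ with $\sup\phi_\mu=0$, and $I(\phi,\phi_\mu)\leq(n+1)\Delta(\mu,\phi)$. The functional $I$ satisfies the triangle inequality up to a multiplicative constant.
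\item[(F2)] The sets $\{\Ent\leq c\}$ are compact. On each of them $E_\alpha$ is continuous, and $\mu\mapsto\phi_\mu$ is continuous for the strong topology \cite[Theorem 2.17]{BBEGZ}.
\item[(F3)] For finite energy potentials, set $\|dw\|_u^2=\int dw\wedge d^cw\wedge\omega_u^{n-1}$. By \cite[Lemma 1.9]{BBEGZ},
$$
\|d(\phi-\psi)\|^2_u\leq C\,I(\phi,\psi)^{2a}\max\{I(\phi,u),I(\psi,u)\}^{1-2a}.
$$
\end{enumerate}
Every measure of finite entropy is a limit of volume forms whose entropies converge. By (F2), the inequalities between functionals below therefore need only be proved for volume forms.

We define
$$
\cJ(\phi)=\frac{d}{ds}\Big|_{s=0}\cE_{\omega+s\theta}(\phi),\qquad \cJ(\mu)=\cJ(\phi_\mu),\qquad M_\gamma=\Ent+\gamma\cJ .
$$
With $V=\int\omega^n$ and $c=nV^{-1}\int\theta\wedge\omega^{n-1}$, the differential of $\cJ$ is
\begin{equation}\label{dJ}
d\cJ(\phi)\cdot w=\frac1V\int_Xw\,(n\theta\wedge\omega_\phi^{n-1}-c\,\omega_\phi^n).
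\end{equation}
The functional $\cJ$ is strongly continuous, and $|\cJ|\leq C(1+E)$ by \eqref{mixed}. By the Chen--Tian formula, $M:=M_1$ is the K-energy normalized to vanish at $\omega$.

\begin{thm}[\cite{CC,BDL,BB}]\label{known}
{\rm (a)} The inequality $M\geq\epsilon E-C$ holds for some $\epsilon,C>0$ if and only if $\Aut(X,L)$ is finite and $c_1(L)$ contains a cscK metric.

{\rm (b)} Assume that $G$ is reductive and the Futaki invariant vanishes, so that $M$ is $G$-invariant. A cscK metric exists if and only if $M(\mu)\geq\epsilon\inf_{g\in G}E(g_*\mu)-C$ for some $\epsilon,C>0$ and all volume forms $\mu$.

{\rm (c)} If a cscK metric exists, the minimizers of $M$ are the volume forms of the cscK metrics, and they form one $G$-orbit.
\end{thm}

We set
$$
\gamma(X,L)=\sup\{\gamma\geq0\mid M_\gamma\text{ is bounded from below}\}\in(0,+\infty].
$$
If $\gamma<\tilde\gamma<\gamma(X,L)$, then $M_\gamma$ is a convex combination of $\Ent$ and $M_{\tilde\gamma}$, so that $M_\gamma\geq\epsilon\,\Ent-C$ for some $\epsilon>0$. In view of \eqref{alpha} and $|\cJ|\leq C(1+E)$, it follows that the conditions in Theorem \ref{known}(a) are equivalent to $\gamma(X,L)>1$.

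\subsection{The signed coupled free energy}

The energy is homogeneous of degree one in the class, so
$$
F_\ell=\Ent+\ell(E_{\omega'}-E_\omega).
$$
Estimates of the following kind are due to Boucksom--Jonsson \cite{BJdiv,BJsyn}. We include proofs of the form that we need.

\begin{lemma}\label{holder}
Let $\phi,\psi\in\cH(\omega)$ and $A\geq1$ satisfy $I(\phi,0),I(\psi,0)\leq A$. Then
$$
|\cJ(\phi)-\cJ(\psi)|\leq C\,I(\phi,\psi)^aA^{1-a}.
$$
\end{lemma}

\begin{proof}
Put $w=\phi-\psi$, $\phi_t=\psi+tw$ and $u=(\phi+\psi)/3$. We have $I(u,0)\leq CA$, so (F1) and (F3) give
$$
\|dw\|_u\leq C\,I(\phi,\psi)^aA^{1/2-a},\qquad \|d\phi_t\|_u\leq CA^{1/2}.
$$
Choose a smooth function $f$ with $n\theta\wedge\omega^{n-1}-c\omega^n=dd^cf\wedge\omega^{n-1}$. The form $n\theta\wedge\omega_{\phi_t}^{n-1}-c\omega_{\phi_t}^n$ is then a linear combination of $dd^cf\wedge\omega^{n-1}$ and of forms $dd^c\phi_t\wedge T$. Here $T$ is a product of $n-1$ factors taken from $\omega$, $\omega_{\phi_t}$ and the K\"ahler form $\theta+C\omega$. Each such $T$ satisfies $0\leq T\leq C\omega_u^{n-1}$. We integrate by parts in \eqref{dJ} and apply the Cauchy--Schwarz inequality to obtain
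$$
|d\cJ(\phi_t)\cdot w|\leq C\|dw\|_u(1+\|d\phi_t\|_u).
$$
Integration over $t\in[0,1]$ finishes the proof.
\end{proof}

\begin{prop}\label{difference}
For every $\mu$ of finite entropy,
$$
|F_\ell(\mu)-M(\mu)|=\left|\ell\,(E_{\omega'}-E_\omega)(\mu)-\cJ(\mu)\right|\leq C\ell^{-a}A_\mu .
$$
\end{prop}

\begin{proof}
We may assume that $\mu$ is a volume form. Write $A=A_\mu$ and $s=1/\ell$. Let $\phi\in\cH(\omega)$ and $\phi'\in\cH(\omega')$ be the potentials of $\mu$ with supremum $0$. There is $\tau=O(s)$ such that $(1-\tau)\phi\in\cH(\omega')$ and $\psi:=(1-\tau)\phi'\in\cH(\omega)$.

For $u\in\{\phi,\phi'\}$ consider
$$
f_u(\sigma,t)=\cE_{\omega+\sigma\theta}(tu)-t\int_Xu\,d\mu,\qquad (\sigma,t)\in[0,s]\times[0,1].
$$
After multiplication by $\int(\omega+\sigma\theta)^n$ this is a polynomial in $(\sigma,t)$, and its coefficients are $O(A)$ by \eqref{mixed}. Hence the derivatives of $f_u$ of order at most two are $O(A)$. The Monge--Amp\`ere equations for $\phi$ and $\phi'$ say that $\partial_tf_\phi(0,1)=0$ and $\partial_tf_{\phi'}(s,1)=0$.

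Taylor's formula at $(0,1)$ gives
\begin{equation}\label{lowdiff}
E_{\omega'}(\mu)\geq f_\phi(s,1-\tau)=E(\mu)+s\cJ(\phi)+O(s^2A).
\end{equation}
Next we expand $f_{\phi'}$ at $(s,1)$. Since $\partial_\sigma f_{\phi'}(s,1)=\partial_\sigma f_{\phi'}(0,1-\tau)+O(sA)=\cJ(\psi)+O(sA)$, we find
\begin{equation}\label{updiff}
E(\mu)-\Delta(\mu,\psi)=f_{\phi'}(0,1-\tau)=E_{\omega'}(\mu)-s\cJ(\psi)+O(s^2A).
\end{equation}
The numbers $\cJ(\phi)$, $\cJ(\psi)$, $I(\phi,0)$ and $I(\psi,0)$ are $O(A)$ by \eqref{mixed}. So \eqref{lowdiff} and \eqref{updiff} imply $\Delta(\mu,\psi)\leq CsA$. By (F1) and Lemma \ref{holder}, $|\cJ(\psi)-\cJ(\phi)|\leq Cs^aA$. Substituting this into \eqref{updiff} gives the upper bound for $E_{\omega'}-E_\omega$, and \eqref{lowdiff} is the lower bound.
\end{proof}

\section{Slater determinants and estimates for the canonical volume forms}

In \S\ref{quantized} and \S\ref{compare}, the symbols $(\bL,\alpha,d,D)$ stand for either $(\bL,\omega,d,D)$ or $(\bL',\omega',d',D')$, unless stated otherwise. We normalize $D$ by using an orthonormal basis $(s_i)$ for $L^2(dV)$.

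\subsection{The quantized energy}\label{quantized}

For $y\in X$ let $e(y)\in\mathbb C^d$ be the column vector of the values $s_i(y)$ in a unit frame of $\bL_y$. For a positive definite Hermitian matrix $H$ we put
$$
\phi_H=\frac1k\log\frac{e^*He}{d}\in\cH(\alpha),\qquad
\Psi(\mu,H)=\frac{\log\det H}{kd}-\int_X\phi_H\,d\mu,\qquad
E_k(\mu)=\sup_H\Psi(\mu,H).
$$
The function $\Psi$ is unchanged when $H$ is multiplied by a constant. We call $H$ {\it normalized} if its largest eigenvalue is $1$, and then we write
$$
r(H)=-\frac{\log\det H}{kd}\geq0 .
$$
When both line bundles occur, $E_k'$ denotes the energy for $\bL'$, and unprimed symbols refer to $\bL=kL$.

The supremum defining $E_k(\mu)$ is the variational problem for balanced metrics relative to a measure \cite{Don,BBGZ}. Call $x\in X^N$ {\it general} if, for both line bundles, any $d$ of the vectors $e(x_j)$ are linearly independent. General configurations form a nonempty Zariski open set, and they are stable for the action of $SL(d,\mathbb C)$ because $N>d$. By the Kempf--Ness theorem (see also \cite{Tyl}), $\Psi(\delta_x,\cdot)$ then has a unique normalized maximizer $H_x$, which depends continuously on $x$. For $\bL=kL$ we define
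$$
\omega_x=\omega+dd^c\phi_{H_x}.
$$

The next proposition rests on the following theorem of Gurvits \cite{Gur}. Let $P$ be a homogeneous polynomial of degree $N$ in $N$ variables, with nonnegative coefficients and without zeros in $\{\mathrm{Re}\,t_j>0\text{ for all }j\}$. Then the coefficient of $t_1\cdots t_N$ in $P$ is at least
$$
\frac{N!}{N^N}\inf_{t_j>0}\frac{P(t)}{t_1\cdots t_N}.
$$

\begin{prop}\label{gurvits}
For general $x\in X^N$,
$$
0\leq\log D(x)+kNE_k(\delta_x)\leq N .
$$
\end{prop}

\begin{proof}
Write $e_j=e(x_j)$ and $p=N/d$. For every $H$ we have
\begin{equation}\label{psi}
\exp(-kN\Psi(\delta_x,H))=d^{-N}(\det H)^{-p}\prod_je_j^*He_j .
\end{equation}
Hadamard's inequality bounds $\det H\cdot|\det S|^2$ on a block by the product of the numbers $e_j^*He_j$ in that block. Hence $D(x)\leq(d^d/d!)^p\exp(-kN\Psi(\delta_x,H))$. Since $d^d/d!\leq \exp(d)$, the upper bound follows.

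For the lower bound let $P(t)=\det(\sum_jt_je_je_j^*)^p$. The $e_j$ span $\mathbb C^d$, so $P$ has no zeros with all $\mathrm{Re}\,t_j>0$. By the Cauchy--Binet formula, its coefficients are nonnegative and the coefficient of $t_1\cdots t_N$ is $N!\,D(x)$.

Given $t_j>0$, take $H=(\sum_jt_je_je_j^*)^{-1}$. Then $\sum_jt_je_j^*He_j=d$, and so $\prod_jt_je_j^*He_j\leq(d/N)^N$. Using \eqref{psi}, we obtain
$$
\frac{P(t)}{t_1\cdots t_N}\geq(\det H)^{-p}\Big(\frac Nd\Big)^N\prod_je_j^*He_j\geq N^N\exp(-kNE_k(\delta_x)).
$$
The theorem of Gurvits now gives $D(x)\geq\exp(-kNE_k(\delta_x))$.
\end{proof}

Since $k/\ell=\ell$, applying this to both line bundles yields
\begin{equation}\label{rho}
\left|\frac1N\log\rho_\ell(x)+\ell\,(E_k'-E_k)(\delta_x)\right|\leq\frac1\ell .
\end{equation}

\subsection{Comparison with the pluricomplex energy}\label{compare}

We use the asymptotics of the Bergman function $B=e^*e$ in the form
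\begin{equation}\label{bergman}
\left\|\frac{n!\,B\,dV}{k^n\alpha^n}-1\right\|_{C^2}\leq\frac Ck .
\end{equation}
For $kL$ this is the Tian--Catlin--Zelditch expansion. The expansion is local, and it is uniform when $k^{-1}$ times the curvature stays in a $C^\infty$-compact family of K\"ahler forms. It therefore holds also for $kL+\ell K_X$; see \cite{CLMM} for the formulation for sequences of line bundles. In particular $d$ is comparable to $k^n$, and
\begin{equation}\label{bergman2}
\|\phi_{\rm Id}\|_{C^2}\leq\frac Ck,\qquad \frac{B\,dV}{d}=(1+O(k^{-1}))\,\MA_\alpha(0)=(1+O(k^{-1}))\,\MA_\alpha(\phi_{\rm Id}).
\end{equation}

Let $H$ be normalized. Its smallest eigenvalue is at least $\det H$, and $\int e^*He\,dV=\mathrm{tr}\,H\geq1$. Therefore
\begin{equation}\label{range}
-d\,r(H)-\frac Ck\leq\phi_H\leq\frac Ck,\qquad \sup_X\phi_H\geq-C .
\end{equation}
Combined with \eqref{alpha}, this gives
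\begin{equation}\label{crude}
\Psi(\mu,H)\leq CA_\mu-r(H).
\end{equation}

The two convexity arguments in the next proof come from \cite{BBGZ,RTZ,Zh,BerQP}. We keep track of two negative terms in \eqref{Q1}, both of which are needed later.

\begin{prop}\label{quant}
Let $\mu$ have finite entropy. For every normalized $H$,
\begin{equation}\label{Q1}
\Psi(\mu,H)\leq E_\alpha(\mu)-\frac12\Delta_\alpha(\mu,\phi_H)-\frac{r(H)}k+\frac{CA_\mu}k .
\end{equation}
Moreover,
\begin{equation}\label{Q2}
E_k(\mu)\geq E_\alpha(\mu)-\frac{CA_\mu}k .
\end{equation}
\end{prop}

\begin{proof}
Write $r=r(H)$. The path $\psi_t=\phi_{H^t}$ is a smooth subgeodesic, so $\cE_\alpha(\psi_t)$ is convex in $t$. Its initial velocity is $\dot\psi_0=e^*(\log H)e/(kB)$. This function is nonpositive and satisfies $\int\dot\psi_0\,B\,dV/d=-r$. By \eqref{bergman2},
$$
\cE_\alpha(\phi_H)\geq\cE_\alpha(\phi_{\rm Id})+\int_X\dot\psi_0\,\MA_\alpha(\phi_{\rm Id})\geq-r-\frac{C_1(1+r)}k
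$$
for a constant $C_1$. Equivalently,
$$
\Psi(\mu,H)\leq E_\alpha(\mu)-\Delta_\alpha(\mu,\phi_H)+\frac{C_1(1+r)}k .
$$
Take the convex combination of this inequality and \eqref{crude} in which the latter has weight $(C_1+1)/k\leq1/2$. Since $E_\alpha\geq0$, the result is \eqref{Q1}.

To prove \eqref{Q2}, let $\phi\in\cH(\alpha)$ satisfy $\sup\phi=0$ and $\cE_\alpha(\phi)\geq\int\phi\,d\mu$. Such potentials suffice to compute $E_\alpha(\mu)$, and $|\cE_\alpha(\phi)|\leq CA_\mu$ by \eqref{alpha}. Let $\phi_t$ be Chen's geodesic from $0$ to $\phi$ \cite{Chen}. Then $\dot\phi_0\leq\phi\leq0$ and $\int\dot\phi_0\,\MA_\alpha(0)=\cE_\alpha(\phi)$. Choose $\tau=O(k^{-1})$ with $\tau>0$ and $k\tau\alpha\geq\theta$, and consider the Gram matrices
$$
\Gamma_t=\int_Xe\,e^*\exp(-k(1-\tau)\phi_t)\,dV .
$$
They represent the canonical $L^2$-norms on $H^0(X,K_X+(\bL-K_X))$ for a family of metrics on $\bL-K_X$. The total curvature of this family, including the $t$-direction, is
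$$
k(1-\tau)(\alpha+dd^c\phi_t)+k\tau\alpha-\theta\geq0 .
$$
By Berndtsson's theorem \cite{Bern}, $-\log\det\Gamma_t$ is convex in $t$. Since $\Gamma_0={\rm Id}$, the matrix $H=\Gamma_1^{-1}$ satisfies
$$
\frac{\log\det H}{kd}\geq(1-\tau)\int_X\dot\phi_0\,\frac{B\,dV}d\geq\Big(1+\frac Ck\Big)\cE_\alpha(\phi).
$$
On the other hand $\int\exp(k(\phi_H-(1-\tau)\phi))\,dV=1$, so
$$
\int_X\phi_H\,d\mu\leq(1-\tau)\int_X\phi\,d\mu+\frac{\Ent(\mu)}k .
$$
These two inequalities and \eqref{alpha} give $\Psi(\mu,H)\geq\cE_\alpha(\phi)-\int\phi\,d\mu-CA_\mu/k$. Taking the supremum over $\phi$ proves \eqref{Q2}.
\end{proof}

\subsection{The upper estimate}

From now on $\gamma$ ranges over a fixed compact subinterval of $(0,\infty)$, on which the constants may depend. Let $\cT$ be the compact space of closed positive $(1,1)$-currents in $c_1(L)$.

\begin{prop}\label{upper}
Let $\mathcal C\subset\cP(X)$ be closed and convex, and let $\mathcal U\subset\cT$ be closed. Then
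$$
\frac1N\log\int_{\{\delta_x\in\mathcal C,\ \omega_x\in\mathcal U\}}\rho_\ell^\gamma\,dV^{\otimes N}
\leq-\inf\left\{M_\gamma(\mu)+\frac{\gamma\ell}2\Delta(\mu,\phi)-C\ell^{-a}A_\mu\right\},
$$
where the infimum is over $\mu\in\mathcal C$ of finite entropy and $\phi\in\cH(\omega)$ with $\omega_\phi\in\mathcal U$.
\end{prop}

\begin{proof}
We split the integral according to the value of $H_x$. Say that $H$ and $\tilde H$ are {\it close} if $H\leq2\tilde H$ and $\tilde H\leq2H$. Among the normalized $H$ with $\omega+dd^c\phi_H\in\mathcal U$, choose a maximal set $\mathcal N$ in which no two elements are close.

Fix an integer $j\geq0$. A normalized matrix with $r(H)\leq j+1$ has all eigenvalues at least $\varepsilon=\exp(-kd(j+1))$. Two such matrices at distance at most $\varepsilon$ in operator norm are close. Comparing volumes in the $d^2$-dimensional space of Hermitian matrices, we see that $\mathcal N$ contains at most $(3/\varepsilon)^{d^2}\leq\exp(3kd^3(j+1))$ of them. Since $N$ is comparable to $k^{4n+3}$ and $kd^3$ to $k^{3n+1}$, we obtain
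\begin{equation}\label{net}
\sum_{H\in\mathcal N}\exp\Big(-\frac{\gamma N}\ell r(H)\Big)\leq\sum_{j\geq0}\exp\Big(3kd^3(j+1)-\frac{\gamma Nj}\ell\Big)\leq\exp(N/\ell).
\end{equation}

For $H\in\mathcal N$, let $\Omega_H$ be the set of general $x$ such that $\delta_x\in\mathcal C$ and $H_x$ is close to $H$. By maximality these sets cover the domain of integration up to a null set. On $\Omega_H$ we have $E_k(\delta_x)\leq\Psi(\delta_x,H)+2/k$. So \eqref{rho} gives
$$
\rho_\ell^\gamma\leq\exp(CN/\ell)\,f_H,\qquad f_H(x):=\exp\big(\gamma N\ell\,(\Psi(\delta_x,H)-E_k'(\delta_x))\big).
$$
The function $f_H$ is bounded, because $E'_k\geq-C/k$.

Put $z_H=\int_{\Omega_H}f_H\,dV^{\otimes N}$, and suppose that $z_H>0$. Consider the probability measure $\Pi=z_H^{-1}1_{\Omega_H}f_H\,dV^{\otimes N}$ and its barycenter $\mu=\int\delta_x\,d\Pi(x)$. Then $\mu$ has bounded density, and it belongs to $\mathcal C$ because $\mathcal C$ is closed and convex. Superadditivity and convexity of the entropy give $\Ent(\Pi\,|\,dV^{\otimes N})\geq N\,\Ent(\mu)$. As $\Psi(\cdot,H)$ is affine and $E_k'$ is convex, we get
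$$
\frac1N\log z_H=\frac1N\Big(\int\log f_H\,d\Pi-\Ent(\Pi\,|\,dV^{\otimes N})\Big)\leq\gamma\ell\,(\Psi(\mu,H)-E_k'(\mu))-\Ent(\mu).
$$
We now apply \eqref{Q1} to $\bL$, \eqref{Q2} to $\bL'$, and then Proposition \ref{difference}. Since $\ell/k=1/\ell$, the result is
$$
\frac1N\log z_H\leq-M_\gamma(\mu)-\frac{\gamma\ell}2\Delta(\mu,\phi_H)-\frac\gamma\ell r(H)+C\ell^{-a}A_\mu .
$$
Summing over $H\in\mathcal N$ with the help of \eqref{net} completes the proof.
\end{proof}

\subsection{The lower estimate}

For the stability criterion it is essential that the constants in the next proposition do not depend on $\mu$.

\begin{prop}\label{lower}
For every volume form $\mu$ there is a Borel set $\Omega_\mu\subset X^N$ of general configurations, with $\mu^{\otimes N}(\Omega_\mu)\geq1-C/\ell$, that has the following properties.

{\rm (a)} $\Delta(\mu,\phi_{H_x})\leq CA_\mu/k$ for $x\in\Omega_\mu$.

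{\rm (b)} If $\Omega\subset\Omega_\mu$ is a Borel set and $\mu^{\otimes N}(\Omega)\geq1-\eta\geq1/2$, then
$$
\frac1N\log\int_\Omega\rho_\ell^\gamma\,dV^{\otimes N}\geq-M_\gamma(\mu)-C(\eta+\ell^{-a})A_\mu .
$$
\end{prop}

\begin{proof}
We first work with either of the two line bundles. The sets $\{\phi_H\leq t\}$ are preimages of half-spaces under the map $y\mapsto e(y)e(y)^*$ from $X$ to $\mathbb R^{d^2}$. They therefore form a class of Vapnik--Chervonenkis dimension at most $d^2+1$. Put
$$
{\rm dev}(x)=\sup_{H,t}\big|\delta_x(\phi_H\leq t)-\mu(\phi_H\leq t)\big| .
$$
By the uniform law of large numbers \cite[Theorem 8.3.23]{Ver}, the mean of ${\rm dev}$ under $\mu^{\otimes N}$ is at most $Cd/\sqrt N$, with an absolute constant $C$. Let $\Omega_\mu$ be the set of general $x$ with ${\rm dev}(x)\leq1/(kd)$ for both line bundles. By Markov's inequality, its complement has measure at most $Ck^{2n+1}/\sqrt N\leq C/\ell$.

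Let $x\in\Omega_\mu$ and let $H$ be normalized. Integrating distribution functions over the interval in \eqref{range}, we find
\begin{equation}\label{dev}
|\Psi(\delta_x,H)-\Psi(\mu,H)|\leq\frac{r(H)+1}k .
\end{equation}
The term $-r(H)/k$ in \eqref{Q1} absorbs this error, and we obtain
$$
E_k(\delta_x)=\Psi(\delta_x,H_x)\leq E_\alpha(\mu)-\frac12\Delta_\alpha(\mu,\phi_{H_x})+\frac{CA_\mu}k .
$$
In the other direction, \eqref{Q2} provides a normalized $H$ with $\Psi(\mu,H)\geq E_\alpha(\mu)-CA_\mu/k$. By \eqref{crude} it satisfies $r(H)\leq CA_\mu$. So \eqref{dev} gives
$$
E_k(\delta_x)\geq E_\alpha(\mu)-\frac{CA_\mu}k .
$$
This proves (a), and it shows that $|E_k(\delta_x)-E_\alpha(\mu)|\leq CA_\mu/k$ for both line bundles.

By \eqref{rho} and Proposition \ref{difference}, it follows that
$$
\frac1N\log\rho_\ell\geq-\cJ(\mu)-C\ell^{-a}A_\mu\qquad\text{on }\Omega_\mu .
$$
Finally, relative entropy decreases when both measures are pushed forward by the indicator function of $\Omega$. Hence
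$$
N\,\Ent(\mu)\geq-(1-\eta)\log dV^{\otimes N}(\Omega)-\log2 .
$$
The last two inequalities imply (b).
\end{proof}

\section{Gibbs stability and the existence of cscK metrics}

\subsection{Convergence of the microscopic stability thresholds}

\begin{thm}\label{threshold}
We have $\lim_{\ell\to\infty}\gamma_\ell(X,L)=\gamma(X,L)$, and the three conditions of Theorem \ref{A} are equivalent.
\end{thm}

\begin{proof}
Let $0<\gamma<\gamma(X,L)$, so that $M_\gamma\geq\epsilon\,\Ent-C$ for some $\epsilon>0$. For large $\ell$, the right-hand side in Proposition \ref{upper} with $\mathcal C=\cP(X)$ and $\mathcal U=\cT$ is finite. Thus $\liminf_\ell\gamma_\ell(X,L)\geq\gamma(X,L)$.

Conversely, suppose that $\gamma<\gamma_\ell(X,L)$ for one large $\ell$. Apply Proposition \ref{lower}(b) with $\Omega=\Omega_\mu$. It shows that
$$
(1+C\ell^{-a})\,\Ent(\mu)+\gamma\cJ(\mu)\geq-\frac1N\log\int_{X^N}\rho_\ell^\gamma\,dV^{\otimes N}-C
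$$
for every volume form $\mu$. The right-hand side is finite and independent of $\mu$. Hence
\begin{equation}\label{onelevel}
\gamma<\gamma_\ell(X,L)\quad\Longrightarrow\quad\gamma(X,L)\geq\frac\gamma{1+C\ell^{-a}} .
\end{equation}
This gives $\limsup_\ell\gamma_\ell(X,L)\leq\gamma(X,L)$, and the convergence is proved.

Condition (i) is equivalent to $\gamma(X,L)>1$, and therefore to (ii). Clearly (ii) implies (iii). Let $C_0$ be the constant in \eqref{onelevel} for the interval $\gamma\in[1,2]$, and take $\ell_0$ so large that \eqref{onelevel} holds and $C_0\ell^{-a}<1$ for $\ell\geq\ell_0$. Then (iii) and \eqref{onelevel} imply $\gamma(X,L)>1$.
\end{proof}

\subsection{Automorphisms and the reduced threshold}\label{aut}

In this subsection we assume that $G$ is reductive and that the Futaki invariant vanishes. We fix a maximal compact subgroup $G_c\subset G$ with Lie algebra $\mathfrak g_c$, and we take $\omega$ to be $G_c$-invariant.

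For $g\in G$ define $u_g$ by $g^*\omega=\omega+dd^cu_g$ and $\cE(u_g)=0$. Every $g$ can be written as $g_c\exp(\sqrt{-1}\xi)$ with $g_c\in G_c$ and $\xi\in\mathfrak g_c$, and $u_g$ depends only on $\xi$. The function $t\mapsto u_{\exp(t\sqrt{-1}\xi)}(y)$ is convex, and it is strictly convex unless $\xi$ vanishes at $y$. Its derivative at $t=0$ is $\langle m(y),\xi\rangle$, where $m:X\to\mathfrak g_c^*$ is the suitably scaled moment map with $\int m\,dV=0$. We write $m(\mu)=\int m\,d\mu$ and fix an invariant norm on $\mathfrak g_c$.

\begin{definition}\label{defred}
Let $U_\ell$ be the set of $x\in X^N$ such that $|m(\delta_{gx})|<1/\ell$ for some $g\in G$. We define $\gamma^{\rm red}_\ell(X,L)$ as the supremum of those $\gamma$ for which $\rho_\ell^\gamma$ is locally integrable on $U_\ell$.
\end{definition}

The set $U_\ell$ is a Zariski open union of Kirwan--Ness strata \cite{Kir}. So $\gamma_\ell^{\rm red}$ is given by \eqref{lct}, with $F$ restricted to divisors whose center meets $U_\ell$. Loci of this kind were introduced for Fano manifolds in \cite{ABS}, where the link between zero moment and minimal energy in the next lemma is also used.

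\begin{lemma}\label{moment}
Let $\mu$ be a volume form.

{\rm (a)} $\inf_{g\in G}E(g_*\mu)\geq E(\mu)-C|m(\mu)|A_\mu$.

{\rm (b)} There is $g\in G$ with $m(g_*\mu)=0$.

{\rm (c)} If $m(\mu)=m(g_*\mu)=0$, then $g\in G_c$.
\end{lemma}

\begin{proof}
The map $\phi\mapsto g^*\phi+u_g$ is a bijection of $\cH(\omega)$ that preserves $\cE$. Hence
\begin{equation}\label{orbit}
E(g_*\mu)-E(\mu)=\int_Xu_g\,d\mu .
\end{equation}
Let $g=g_c\exp(\sqrt{-1}\xi)$. By convexity, the right-hand side is at least $\langle m(\mu),\xi\rangle$, with strict inequality if $\xi\neq0$. Applying this to $dV$ for $|\xi|=1$, and using convexity again, we get $\sup u_g\geq\int u_g\,dV\geq c_0|\xi|-C$ for some $c_0>0$. By \eqref{alpha},
$$
\int_Xu_g\,d\mu\geq\max\{-|m(\mu)||\xi|,\ c_0|\xi|-CA_\mu\}.
$$
The second expression is nonnegative when $|\xi|\geq CA_\mu/c_0$, and for smaller $|\xi|$ the first is at least $-C|m(\mu)|A_\mu/c_0$. This proves (a).

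The same inequality shows that $g\mapsto E(g_*\mu)$ is proper. Differentiating \eqref{orbit} at a minimizer gives (b). If $g\notin G_c$ in (c), the strict inequality above gives both $E(g_*\mu)>E(\mu)$ and $E(\mu)>E(g_*\mu)$, which is impossible.
\end{proof}

Let $\mathcal C_\ell=\{\mu\in\cP(X)\mid|m(\mu)|\leq1/\ell\}$. This set is closed and convex.

\begin{lemma}\label{coercive}
If $c_1(L)$ contains a cscK metric, there is $\epsilon>0$ such that
$$
M_\gamma(\mu)\geq\epsilon A_\mu-C
$$
for $1\leq\gamma\leq1+\epsilon$, all large $\ell$, and all $\mu\in\mathcal C_\ell$ of finite entropy.
\end{lemma}

\begin{proof}
By Theorem \ref{known}(b)--(c) and Lemma \ref{moment}(a), there is $\epsilon_0>0$ such that
$$
M(\mu)\geq\epsilon_0E(\mu)-C|m(\mu)|A_\mu-C
$$
for volume forms, and hence for all measures of finite entropy. Write
$$
M_\gamma=(1-\eta)M+\eta\,\Ent+(\gamma-1+\eta)\cJ .
$$
Since $|\cJ|\leq C(1+E)$, for small $\eta$ and $\gamma-1$ the last term is absorbed by $(1-\eta)\epsilon_0E$. On $\mathcal C_\ell$ the moment term is absorbed by $\frac\eta2\Ent$ once $\ell$ is large.
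\end{proof}

\begin{thm}\label{poly}
The class $c_1(L)$ contains a cscK metric if and only if $\liminf_\ell\gamma_\ell^{\rm red}(X,L)>1$.
\end{thm}

\begin{proof}
Suppose that a cscK metric exists. By Lemma \ref{coercive} and Proposition \ref{upper}, the function $\rho_\ell^{1+\epsilon}$ is integrable on $\{\delta_x\in\mathcal C_\ell\}$ for large $\ell$. The ideals $\mathfrak a$ and $\mathfrak a'$ are $G$-invariant, and every point of $U_\ell$ is moved by $G$ into the interior of this set. Thus $\gamma^{\rm red}_\ell(X,L)\geq1+\epsilon$.

Conversely, fix $\gamma>1$ with $\gamma<\gamma_\ell^{\rm red}(X,L)$ for all large $\ell$. Then $\rho_\ell^\gamma$ is integrable on the compact set $Y_\ell=\{|m(\delta_x)|\leq1/(2\ell)\}\subset U_\ell$. If $\mu$ is a volume form with $m(\mu)=0$, Chebyshev's inequality gives
\begin{equation}\label{cheb}
\mu^{\otimes N}(Y_\ell)\geq1-C\ell^2/N\geq1-C/\ell .
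\end{equation}
Proposition \ref{lower}(b) with $\Omega=\Omega_\mu\cap Y_\ell$ shows that $(1+C\ell^{-a})\,\Ent+\gamma\cJ$ is bounded from below on such measures. Fix $\ell$ with $1+C\ell^{-a}<\gamma$. By \eqref{alpha}, we get $M\geq\epsilon E-C$ on volume forms of zero moment.

Since $M$ is $G$-invariant, Lemma \ref{moment}(b) gives $M(\mu)\geq\epsilon\inf_gE(g_*\mu)-C$ for all volume forms $\mu$. A cscK metric exists by Theorem \ref{known}(b).
\end{proof}

\section{The large deviation principle}

In this section $c_1(L)$ is assumed to contain a cscK metric, and we keep the notation of \S\ref{aut}. If $\Aut(X,L)$ is finite, then $m=0$ and all moment constraints are empty. We put
$$
Z_\ell=\int_{\{\delta_x\in\mathcal C_\ell\}}\rho_\ell\,dV^{\otimes N},\qquad
\mathbb P_\ell=Z_\ell^{-1}\,1_{\{\delta_x\in\mathcal C_\ell\}}\,\rho_\ell\,dV^{\otimes N}.
$$
For a measure $\mu$ of finite entropy write $T_\mu=\omega+dd^c\phi_\mu$. We define a function on the compact space $\cP(X)\times\cT$ by
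$$
\mathcal I(\mu,T)=\begin{cases}M(\mu)&\text{if }\Ent(\mu)<\infty,\ m(\mu)=0\text{ and }T=T_\mu,\\ +\infty&\text{otherwise.}\end{cases}
$$
It is finite only on the diagonal. By Lemma \ref{coercive} and (F2), it is lower semicontinuous.

\begin{thm}\label{LDP}
For large $\ell$ we have $Z_\ell<\infty$, and
\begin{equation}\label{partition}
-\frac1N\log Z_\ell=\inf M+O(\ell^{-a}).
\end{equation}
Under $\mathbb P_\ell$, the law of $(\delta_x,\omega_x)$ satisfies a large deviation principle on $\cP(X)\times\cT$ with speed $N$ and rate function $\mathcal I-\inf M$. This function vanishes only at $(\mu_0,\omega_0)$, where $\omega_0$ is the unique cscK metric whose normalized volume form $\mu_0$ has zero moment. Consequently $(\delta_x,\omega_x)\to(\mu_0,\omega_0)$ in probability.
\end{thm}

The statements about $\delta_x$ and $\omega_x$ separately, in Theorems \ref{B} and \ref{C}, follow by the contraction principle.

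\begin{proof}
{\it The minimizer.} By Theorem \ref{known}(c) and Lemma \ref{moment}(b)--(c), the minimizers of $M$ with zero moment form one $G_c$-orbit. Let $\mu_0$ be one of them. Its stabilizer in $G$ is the group of isometries of $\omega_0$ lying in $G$, and this is a maximal compact subgroup by the Matsushima--Lichnerowicz theorem. By Lemma \ref{moment}(c) the stabilizer is contained in $G_c$, so it equals $G_c$. Hence the orbit is a single point.

\medskip

{\it The partition function.} By Lemma \ref{coercive}, on $\mathcal C_\ell$ we have
$$
M-C\ell^{-a}A_\mu\geq(1-C'\ell^{-a})M-C'\ell^{-a}\geq\inf M-C''\ell^{-a}.
$$
So Proposition \ref{upper} gives the upper bound for $Z_\ell$. The lower bound follows from Proposition \ref{lower}(b) with $\mu=\mu_0$ and $\Omega=\Omega_{\mu_0}\cap Y_\ell$, using \eqref{cheb}. This proves \eqref{partition}.

It remains to prove the two large deviation bounds for the unnormalized law $\Lambda_\ell$ of $(\delta_x,\omega_x)$ under $Z_\ell\mathbb P_\ell$, with the function $\mathcal I$.

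\medskip

{\it The upper bound.} The space is compact and $\mathcal I$ is lower semicontinuous, so it is enough to treat sets $\mathcal C\times\mathcal U$ as in Proposition \ref{upper}. Let $b$ be a real number such that $N^{-1}\log\Lambda_\ell(\mathcal C\times\mathcal U)>-b$ along a subsequence. We must find a point of $\mathcal C\times\mathcal U$ at which $\mathcal I\leq b$.

Proposition \ref{upper}, applied to $\mathcal C\cap\mathcal C_\ell$, gives $\mu_\ell\in\mathcal C\cap\mathcal C_\ell$ and $\phi_\ell\in\cH(\omega)$ with $\omega_{\phi_\ell}\in\mathcal U$ and
$$
M(\mu_\ell)+\frac\ell2\Delta(\mu_\ell,\phi_\ell)-C\ell^{-a}A_{\mu_\ell}\leq b .
$$
By Lemma \ref{coercive}, the entropies of the $\mu_\ell$ are bounded and $\Delta(\mu_\ell,\phi_\ell)\to0$. By (F2) we may assume that $\mu_\ell\to\mu$ and $T_{\mu_\ell}\to T_\mu$, where $\mu\in\mathcal C$, $m(\mu)=0$ and $M(\mu)\leq b$. By (F1), and (F3) with $u=0$, the forms $d(\phi_\ell-\phi_{\mu_\ell})$ tend to $0$ in $L^2$. Hence $\omega_{\phi_\ell}\to T_\mu$. So $T_\mu\in\mathcal U$ and $\mathcal I(\mu,T_\mu)\leq b$.

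\medskip

{\it The lower bound.} Let $\mathcal O$ be an open set containing a point $(\mu,T_\mu)$ at which $\mathcal I$ is finite. We must show that
$$
\liminf_\ell\frac1N\log\Lambda_\ell(\mathcal O)\geq-M(\mu).
$$

We first reduce to the case of a volume form. Choose volume forms $\mu_j\to\mu$ with converging entropies, so that $m(\mu_j)\to0$. The components of $m$ are linearly independent functions of mean zero. There is thus a linear combination $h_j$ of them, of size $O(|m(\mu_j)|)$, such that
$$
\tilde\mu_j=(1-\eta_j)\mu_j+(\eta_j+h_j)\,dV,\qquad \eta_j=|m(\mu_j)|^{1/2},
$$
has zero moment. For large $j$ this is a volume form. We have $\tilde\mu_j\to\mu$, and $\Ent(\tilde\mu_j)\to\Ent(\mu)$ by convexity and lower semicontinuity. By (F2), we may therefore replace $\mu$ by $\tilde\mu_j$.

Now let $\mu$ be a volume form with zero moment. By Proposition \ref{lower}(a), (F1) and (F3), $\omega_x\to T_\mu$ uniformly for $x\in\Omega_\mu$ as $\ell\to\infty$. By the law of large numbers and \eqref{cheb}, the set
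$$
\Omega=\{x\in\Omega_\mu\cap Y_\ell\mid(\delta_x,\omega_x)\in\mathcal O\}
$$
satisfies $\mu^{\otimes N}(\Omega)\to1$. Proposition \ref{lower}(b) gives the required bound.

\medskip

Together with \eqref{partition}, the two bounds prove the large deviation principle. Convergence in probability follows because the rate function has a unique zero.
\end{proof}

\end{document}
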